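# Leray–Hirsch in Gromov–Witten theory: a closed formula in all genera, and arbitrary fibres

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Varieties are smooth, complex and projective. Cohomology has complex coefficients and includes odd classes, with Koszul signs understood. Curve classes are taken modulo torsion.

Maulik and Pandharipande [MP, Theorem 1] gave a recursion computing the Gromov–Witten theory of $\mathbb P(L\oplus\mathcal O)\to X$ from that of $X$ and $c_1(L)$. Relative theories reduce to absolute ones ([MP, Theorem 2], extended in [MR]), so I consider absolute theories.

**Best previous results.**

- Fan [F] gave a recursion in all genera for every projective bundle $\mathbb P(E)$, and deduced one for blow-ups.
- Coates, Givental and Tseng [CGT] gave an all-genus formula for *split* toric bundles. They showed that such a bundle satisfies the Virasoro conjecture if and only if its base does.
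- In *genus zero*, Iritani–Koto [IK] and Iritani [I2] decomposed the quantum $D$-modules of projective bundles and blow-ups. This underlies the theory of atoms [KKPY]. Genus-zero mirror theorems are also known for non-split toric and flag bundles [K, Fl].
- Guo, Wu and You [GWY] propagate the Virasoro constraints through certain degenerations. OpenAI has announced them for complete intersections (see [GWY]). I also recall an OpenAI announcement that they pass from $X$ to $\mathbb P(E)$, by continuation on a master space. I could not verify this, and I claim no priority for that implication.

**What is new.**

- **Theorem A** replaces the recursions of [MP] and [F] by a closed formula. It holds for every $E$ and every genus, as an identity of classes on $\overline M_{g,n}$.
- **Theorem B** is an all-genus Leray–Hirsch theorem for every Zariski locally trivial fibration, with *arbitrary* fibre. It includes an all-genus decomposition for arbitrary blow-ups.
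- **Theorem C** transfers the Virasoro conjecture along these fibrations and blow-ups, in both directions. In particular the conjecture is a birational invariant of threefolds.

Theorem A is effective. Theorem B is a structure theorem: it involves an algebraic form of analytic continuation and is not by itself an algorithm.

There are two new tools. Theorem 1 splits cohomological field theories without assuming semisimplicity. Theorem 4 is a linear relation among the fixed components of any $\mathbb C^*$-action. The use of master spaces and shift operators follows [I2], and the bookkeeping by blocks follows [KKPY].

## 2. Definitions and statements

### 2.1 Cohomological field theories

A CohFT consists of a free $\mathbb Z/2$-graded module $A$, a perfect pairing $\eta$, a unit $1$, and maps $\Omega_{g,n}:A^{\otimes n}\to H^*(\overline M_{g,n})$ for $n\ge1$, satisfying the symmetry, gluing and unit axioms. Its product is written $*$.

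A series in $z$ is always inserted at a marking by setting $z=-\psi$. The *translation* by $T\in zA[[z]]$ is
$$(T\Omega)_{g,n}(a)=\sum_m \tfrac1{m!}\,p_{m*}\Omega_{g,n+m}(a,T,\dots,T),$$
where $p_m$ forgets $m$ markings. Write $\Omega[u]$ for the translation by $z(u-1)$, when it converges. It is a CohFT with unit $u$. For a scalar $c$ put $\Omega[cu]=c^{2-2g-n}\Omega[u]$, in agreement with the dilaton equation.

An invertible even $\Phi\in \mathrm{Hom}(A',A)[[z]]$ is *symplectic* if $\eta(\Phi(-z)a,\Phi(z)b)=\eta'(a,b)$. Suppose also that $\Phi(0)1'=1$. Then $\Phi^*\Omega$ is the sum over stable graphs, weighted by $1/|\mathrm{Aut}|$, with

- the translate of $\Omega$ by $z(\Phi(z)1'-1)$ at the vertices;
- $\Phi(z)a_i$ on the legs;
- $\big((\Phi(z)\otimes\Phi(z'))\eta'^{-1}-\eta^{-1}\big)/(z+z')$ on the edges.

This is Givental's unit-preserving action. By [PPZ, §2] it yields a CohFT, and
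$$(\Phi\Psi)^*=\Psi^*\Phi^*,\qquad (\Phi^*\Omega)[u]=\Phi^*\big(\Omega[\Phi(0)u]\big).\tag{1}$$

### 2.2 Gromov–Witten theory

Let $\Omega_X^\sigma$ be the Gromov–Witten CohFT of $X$ with Novikov variables $Q$, shifted by an even class $\sigma$. Put $\Omega_X^{\sigma,u}=\Omega_X^\sigma[u]$.

The part of $\sigma$ in $H^0\oplus H^2$ acts only through $Q^d\mapsto e^{\sigma\cdot d}Q^d$, so it may contain logarithms. By dimension, each $Q^d$-coefficient is polynomial in the other components of $\sigma$, in $u$, and in $u_0^{-1}$, where $u_0$ is the $H^0$-component of $u$.

The fundamental solution $M=M_X(\sigma)$ is defined by
$$\eta(Ma,b)=\eta(a,b)+\sum \frac{Q^d}{m!}\Big\langle a,\sigma,\dots,\sigma,\frac b{z-\psi}\Big\rangle_{0,m+2,d}.$$
Let $\mu=p-\frac12\dim X$ on $H^{p,q}$, let $\mathcal E=c_1(X)+\sum(1-p)\sigma^{p,q}$, and put
$$D_X=z\partial_z+\mu-z^{-1}\mathcal E*,$$
using the product of $\Omega_X^\sigma$. It is standard that $M$ is symplectic and that
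$$M1=1+\sigma/z+O(z^{-2}),\qquad z\partial_vM=M\circ(v*),\qquad MD_X=(z\partial_z+\mu-c_1/z)M.$$
Adding $\sigma'\in H^0\oplus H^2$ to $\sigma$ rescales $Q$ as above and multiplies $M$ by $e^{\sigma'/z}$.

I also use the *ancestor–descendant relation* ([KM], [CG, Appendix 2]). It says that inserting $a(z)$ with the $\psi$-class of the space of stable maps is the same as inserting $[M^{-1}a]_+$ into $\Omega_X^\sigma$. Here $[\ ]_+$ discards negative powers of $z$. All these facts hold equivariantly.

### 2.3 The closed formula

Let $E\to X$ have rank $r\ge2$ and Chern roots $\delta_i$. Let $Y=\mathbb P(E)$ be the bundle of lines, and $h=c_1(\mathcal O(1))$. After twisting, assume $E^\vee$ is globally generated. The Novikov monomial of a curve class $\beta$ on $Y$ is $q^{h\cdot\beta}Q^{\pi_*\beta}$.

For each root $\zeta$ of $\zeta^r=q$, define an $H^*(X)$-linear map $I_\zeta$ from $H^*(Y)$ to $H^*(X)$ by
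$$I_\zeta(h^k)=(zq\partial_q)^k\,(-2\pi z)^{-\frac{r-1}2}\int_{x_1\cdots x_r=q}e^{\sum_i(x_i-\delta_i\log x_i)/z}\prod_{i<r}\frac{dx_i}{x_i},\qquad 0\le k<r.\tag{2}$$
The integral means its formal stationary phase expansion at the critical point $x_i=\zeta+O(\delta)$. Thus $I_\zeta=e^{\sigma^\circ_\zeta/z}\Phi^\circ_\zeta$, where
$$\sigma_\zeta^\circ=r\zeta-c_1(E)\log\zeta+\cdots$$
is the critical value and $\Phi^\circ_\zeta$ is a power series in $z$. Both depend only on the Chern classes of $E$. The map $\Phi^\circ=(\Phi_\zeta^\circ)$ is invertible, by the Vandermonde determinant.

Let $s_\zeta$ be formal even classes on $X$, and put $\sigma_\zeta=\sigma_\zeta^\circ+s_\zeta$. The operator on the left below has entries in $\overline{\mathbb C(q)}((z))[[Q,s]]$ and is the identity at $Q=s=0$. It therefore factors uniquely, order by order, as
$$I^{-1}\Big(\bigoplus_\zeta M_X(\sigma_\zeta)\Big)\Phi^\circ=N\,U^{-1},\tag{3}$$
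with $N=1+O(z^{-1})$ and $U$ regular at $z=0$, both equal to $1$ at $Q=s=0$. Factorizations of this kind are used in genus zero in [IK, HYZZ]. Put $\Phi=\Phi^\circ U$, and let $\tau$ be the $z^{-1}$-coefficient of $N(1)$.

**Theorem A.** *The change of variables $s\mapsto\tau$ is invertible, $\Phi$ is symplectic, and in all genera*
$$\Omega_{\mathbb P(E)}^{\tau}=\Phi^*\bigoplus_{\zeta^r=q}\Omega_X^{\sigma_\zeta,\ \Phi_\zeta(0)1}.$$

The right side involves only $c(E)$ and the Gromov–Witten theory of $X$.

### 2.4 Arbitrary fibres

For connected $X$, the *generic theory* is $\Omega_X^{\sigma,u}$ over the domain
$$\mathcal R_X=\mathbb C[\sigma,u,u_0^{-1}][[Q]].$$
Here $u$ is a general even class, and $\sigma$ is a general even class with no components of type $(0,0)$ or $(1,1)$.

Over the algebraic closure of $\mathrm{Frac}\,\mathcal R_X$, the quantum algebra is a product of local algebras. Theorem 1 and Lemma 2 below give a symplectic $\Theta$ with
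$$\Omega_X^{\sigma,u}=\Theta^*\bigoplus_\alpha\Omega_\alpha,\qquad \Theta D_X\Theta^{-1}=\bigoplus_\alpha D_\alpha,$$
with one summand for each local factor. The pairs $(\Omega_\alpha,D_\alpha)$ are the *blocks* of $X$.

Two pairs $(\Omega,D)$ and $(\Omega',D')$ over fields have the same *type* if there are $\mathbb C$-embeddings of both fields into a common field over which
$$\Omega'=\Phi^*\Omega,\qquad \Phi D'\Phi^{-1}=D+c/z$$
for a symplectic $\Phi$ and a scalar $c$. The embeddings play the role of analytic continuation. This is an equivalence relation, by (1) and amalgamation of fields.

Let $[\![X]\!]$ be the sum of the types of the blocks of $X$, in the free abelian group on types. For disconnected $X$, add over the components.

**Theorem B.** *The invariant $[\![X]\!]$ extends to an additive map on $K_0(\mathrm{Var})/([\mathbb A^1]-1)$. In particular:*

1. *If $Y\to X$ is Zariski locally trivial with fibre $V$, then $[\![Y]\!]=[\![X\times V]\!]$. If $V$ is paved by affine spaces, this equals $\chi(V)[\![X]\!]$.*
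2. *If $Z\subset X$ has codimension $r\ge2$, then $[\![\mathrm{Bl}_ZX]\!]=[\![X]\!]+(r-1)[\![Z]\!]$.*

**Theorem C.** *Write $\mathrm{Vir}(X)$ for the Virasoro conjecture for $X$, in all genera and with all insertions [Ge].*

1. *In Theorem B(1), $\mathrm{Vir}(Y)\iff\mathrm{Vir}(X\times V)$. If $V$ is paved by affine spaces, $\mathrm{Vir}(Y)\iff\mathrm{Vir}(X)$.*
2. *In Theorem B(2), $\mathrm{Vir}(\mathrm{Bl}_ZX)$ holds if and only if $\mathrm{Vir}(X)$ and $\mathrm{Vir}(Z)$ both hold.*
3. *$\mathrm{Vir}$ is a birational invariant in dimension at most $3$. It holds for every rational threefold.*

## 3. Splitting a CohFT

**Theorem 1.** *Let $\Omega$ be a CohFT over a local $\mathbb C$-algebra, and let $1=\sum e_\alpha$ be a decomposition into orthogonal idempotents.*

*(a) There are CohFTs $\Omega_\alpha$ on $e_\alpha A$ and a symplectic $\Theta=1+O(z)$ with $\Omega=\Theta^*\bigoplus\Omega_\alpha$.*

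*(b) If $\Psi^*\bigoplus\Omega_\alpha=\bigoplus\Omega'_\alpha$ and $\Psi(0)$ is block diagonal, then $\Psi$ is block diagonal.*

By (b), the submodules $\mathcal M_\alpha=\Theta^{-1}(e_\alpha A[[z]])$ are canonical, and each $\Omega_\alpha$ is unique up to Givental's action. For semisimple algebras, (a) is part of Teleman's classification [T].

*Proof.* It suffices to treat $1=e+f$. Take every input in $eA$ or in $fA$, and call a list of inputs *mixed* if both kinds occur. A CohFT is a direct sum exactly when its mixed classes vanish.

**Genus zero.** Mixed classes vanish in degree $0$. Suppose they vanish in genus zero in complex degrees less than $k$, where $k\geq 1$. For mixed inputs put $\theta=\int_{\overline M_{0,k+3}}\Omega_{0,k+3}$.

The homology of $\overline M_{0,n}$ is spanned by strata. The tensor $\eta^{-1}$ is block diagonal, so every term in the restriction of a mixed class to a stratum has a mixed vertex. Hence the mixed classes vanish in degree $k$ if $\theta=0$.

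Take $a,a'\in eA$, $b,b'\in fA$ and a list $S$ of $k$ further inputs. Pair $\Omega_{0,k+4}$ with the WDVV relation $(aa'|bb')=(ab|a'b')$. A contributing mixed vertex must have dimension $k$, and $a*b=a'*b'=0$. Therefore
$$\theta(a*a',b,b',S)+\theta(a,a',b*b',S)=0.$$
Using this with $b'=f$, reduce to a single input from $eA$. Then, using it with $a'=e$, reduce to a single input from $fA$. This shows that $\theta$ is determined by the bilinear form $\theta(a,b,e,\dots,e)$, with $k+1$ copies of $e$.

Now apply a symplectic transformation $1+Rz^k+O(z^{k+1})$ with $R$ off-diagonal. Degrees below $k$ do not change. In degree $k$, the change is the part of the graph sum linear in $R$, with degree-zero classes at the vertices.

For the inputs $(a,b,e,\dots,e)$, every such term has a mixed vertex, except the one where $R$ acts on $b$. So $\theta(a,b,e,\dots,e)$ changes by $(-1)^k\eta(a,Rb)$.

The even map $R:fA\to eA$ can be chosen freely, and the symplectic condition $R^*=(-1)^{k+1}R$ determines the other half of $R$. Exactly one $R$ therefore makes $\theta$ vanish. Composing the transformations $\exp(Rz^k)$ for $k=1,2,\dots$ removes all mixed classes in genus zero.

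The same computation proves (b). If $\Psi$ were not block diagonal, it would be a block diagonal symplectic map times $1+Rz^k+\cdots$, with $R\ne0$ off-diagonal. This would create a nonzero $\theta$.

**Higher genus.** I claim that all mixed classes now vanish. Let $g\ge1$ and assume the claim in lower genus. Let the first two inputs be $a\in eA$ and $b\in fA$, and put
$$\omega_m=\Omega_{g,n+m}(a,b,\dots,\underbrace{e,\dots,e}_m).$$
Let $\Delta_S$ be the divisor of curves with a rational tail carrying the markings $S$. Put $\Delta_{ij}=\sum_{S\ni i,j}\Delta_S$; this class is pulled back from $\overline M_{g,2}$. For each new marking $j$, put $x_j=\Delta_{1j}-\Delta_{2j}$.

Let $p$ forget the marking $j$. In genus zero, a class with an insertion of $e$ at $j$ is either zero or a pullback under $p$. Hence $p_*(\Delta_S\,\omega_m)=0$ if $j\in S$ and $|S|\ge3$. The terms with $|S|=2$ insert $e*a=a$ and $e*b=0$. So $p_*(x_j\omega_m)=\omega_{m-1}$. The other $x_{j'}$ are pulled back under $p$, and therefore
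$$\omega_0=p_{m*}\Big(\omega_m\prod_jx_j\Big).\tag{4}$$

Let $C\to M^{rt}_{g,2}$ be the smooth genus $g$ curve over the locus of curves with rational tails. On $M^{rt}_{g,n+m}$, the class $x_j$ is pulled back from the fibre power $C^m$. It has degree zero on the $j$th factor, so it restricts to zero in the cohomology of each fibre. It thus lies in the first step of the Leray filtration.

That filtration is multiplicative, so $\prod x_j$ vanishes on $M^{rt}_{g,n+m}$ once $m>2\dim M_{g,2}^{rt}$. This is an elementary cohomological form of the smash nilpotence of Voevodsky and Voisin.

By [D, Corollaire 8.2.8], $\prod x_j$ is then a sum of Gysin images under gluing maps whose vertices all have genus less than $g$. By the gluing axiom and induction, $\omega_m$ pulls back to zero under each such map. Now (4) gives $\omega_0=0$. ∎

### Compatibility with differential operators

I use Givental's quantization formalism [G2, CG, CGT], with $z$ replaced by $-z$. The ancestor potential
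$$\mathcal A_\Omega=\exp\sum\frac{\hbar^{g-1}}{n!}\int\Omega_{g,n}(\mathbf t,\dots,\mathbf t)$$
is regarded as a function of $z1+\mathbf t(z)$. The space $A((z))$ has the symplectic form $\langle v,v'\rangle=\mathrm{Res}\,\eta(v(-z),v'(z))\,dz$.

Say that an infinitesimally symplectic operator $l$ *preserves* $\Omega$ if its quantization multiplies $\mathcal A_\Omega$ by a scalar. The same term applies to $\partial+l$, where $\partial$ is a derivation of the coefficient field, acting in a basis where $\eta$ is constant. For an operator $D$ as in §2, put
$$l_m(D)=z^{-1}\big(z(D+\tfrac12)\big)^{m+1},\qquad m\ge-1.$$

The following facts are standard.

**(Q1)** The transformation $\Phi^*$ acts on potentials as the quantization of $\Phi^{-1}$. Hence $l$ preserves $\Omega$ if and only if $\Phi^{-1}l\Phi$ preserves $\Phi^*\Omega$.

**(Q2)** Up to a scalar, the potential of $\Omega_X^{\sigma,u}$ is the expansion at $zu$ of $\widehat M^{-1}\mathcal D_X$, where $\mathcal D_X$ is the descendant potential. This has three consequences:

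- If $\partial Q=0$, then $\partial+z^{-1}(\partial\sigma)*$ preserves $\Omega_X^{\sigma,u}$.
- The operator $l_m(D_X)$ preserves the generic theory if and only if the Virasoro operator $L_m$ multiplies $\mathcal D_X$ by a scalar.
- The operator $D_X+\frac12$ always preserves $\Omega_X^{\sigma,u}$, by Hori's equation $L_0\mathcal D_X=0$.

**Lemma 2.** *Let $\mathsf m\in\mathrm{End}(A)((z))$. If $z\partial_z+\frac12+\mathsf m$ or $\partial+\mathsf m$ preserves $\Omega_1\oplus\Omega_2$, then $\mathsf m$ is block diagonal.*

*Proof.* Let $\mathcal C_i$ be the graph of the differential of the genus-zero potential of $\Omega_i$. In the $\hbar^{-1}$-part of the equation, the only term involving both summands is $\langle \mathsf m_{21}x_1,x_2\rangle$, with $x_i\in\mathcal C_i$. Differentiating once in each summand gives $\langle \mathsf m_{21}v_1,v_2\rangle=0$ for all tangent vectors $v_i$ to $\mathcal C_i$.

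At $\mathbf t_2=0$ the tangent space is $A_2[[z]]$. By the string equation, $e^{s/z}a$ is tangent to $\mathcal C_1$ at $\mathbf t_1=s\cdot1$, for every $a\in A_1$. So $z^{-j}\mathsf m_{21}a\in A_2[[z]]$ for all $j$, which forces $\mathsf m_{21}=0$. By symmetry $\mathsf m_{12}=0$. ∎

By (Q1), (Q2) and Lemma 2, the operators $D_X$ and $z\partial+(\partial\sigma)*$ respect the decomposition into the $\mathcal M_\alpha$. This completes the definition of blocks.

## 4. Localization as a Givental transformation

This section extends the localization formulas of [G2, CGT] to arbitrary $\mathbb C^*$-actions, at the level of classes.

Let $\mathbb C^*$ act on $W$, with equivariant parameter $\lambda$ of Hodge type $(1,1)$. Choose a Hodge-homogeneous $\mathbb C[\lambda]$-basis $\phi_i$ of equivariant cohomology. Let $\tau=\sum\tau^i\phi_i$, summed over the even $\phi_i$.

For a fixed component $i_F:F\to W$, write the equivariant Chern roots of its normal bundle $\mathcal N_F$ as $\nu=w\lambda+\rho$. Put $\ell(\nu)=\nu-\nu\log\nu$ and
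$$G(\nu)=\exp\sum_{m\ge0}(-1)^m\frac{B_m}{m!}\ell^{(m)}(\nu)z^{m-1},\qquad G_F=\prod_\nu G(\nu),$$
where $B_m$ are the Bernoulli numbers and $B_1=-\frac12$. Then $G(\nu-z)=\nu G(\nu)$. By Stirling's formula, $G(\nu)$ is the stationary phase expansion of $(-2\pi z)^{-1/2}\int e^{(x-\nu\log x)/z}\,dx/x$.

Write $G_F=c_F\,e^{\sigma_F^\sharp/z}G'_F$, where
$$c_F=\prod(w\lambda)^{-1/2},\qquad \sigma_F^\sharp=\sum\big(\ell(w\lambda)-\rho\log(w\lambda)\big),\qquad G'_F=1+O(\lambda^{-1}).$$
Work over $\Lambda=\mathbb C((\lambda^{-1/2}))[[Q,\tau]]$, expanding rational functions at $\lambda=\infty$. Call an element *small* if it is $O(\lambda^{-1})$ at $Q=\tau=0$. Curve classes of $F$ are pushed forward to $W$.

**Proposition 3.** *There are classes $\sigma_F=\sigma_F^\sharp+(\text{small})$ and a symplectic $\Phi=(\Phi_F)$ over $\Lambda$ such that the equivariant theory of $W$ satisfies*
$$\Omega_W^\tau=\Phi^*\bigoplus_F\Omega_F^{\sigma_F,\ \Phi_F(0)1},\tag{5}$$
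$$M_F(\sigma_F)\,\Phi_F=G_F\,i_F^*\,M_W(\tau).\tag{6}$$
*For the usual grading with $\deg\lambda=\deg z=1$, the class $\sigma_F-\sigma_F^\sharp$ is homogeneous of degree $1$, and $\Phi_F/c_F$ is homogeneous of degree $0$.*

*Proof.* **Step 1: localization.** Apply virtual localization [GP] to a class on $\overline M_{g,n}$ defined by descendant insertions $a_i(z)$ on $W$.

The domain of a fixed stable map consists of connected subcurves mapped into the fixed locus (the vertices) and maximal chains of rational curves covering orbit closures. There is at least one vertex, since $n\ge1$ and $2g-2+n>0$. Each node joining a chain to a vertex has nonzero weight.

By the normalization sequence, the contributions factor. A vertex contributes
$$[\overline M_{g',n'}(F,d)]^{vir}/e(R\pi_*f^*\mathcal N_F).$$
A chain, integrated over its moduli together with its node-smoothing factors, contributes descendant insertions at the vertices it meets. These depend only on the chain and its markings, and have positive Novikov degree.

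**Step 2: removing the twist.** Grothendieck–Riemann–Roch on the universal curve [CG, Appendix 1] expresses $-\log e(R\pi_*f^*\mathcal N_F)$, against the virtual class, as
$$\sum_{\nu,m}\frac{B_m}{m!}\Big[\pi_*\big(f^*\ell^{(m)}(\nu)\,\psi_{n'+1}^m\big)-\sum_i\mathrm{ev}_i^*\ell^{(m)}(\nu)\,\psi_i^{m-1}+\tfrac12j_*\Big(\mathrm{ev}^*\ell^{(m)}(\nu)\!\!\sum_{a+b=m-2}\!\!\psi^a(-\psi')^b\Big)\Big].$$
Here $j$ is the gluing map and $\psi_i^{-1}=0$. The terms containing $\log(w\lambda)$ exponentiate to $c_F^{2-2g'}e^{\sigma^\sharp_F\cdot d}$. The others are $O(\lambda^{-1})$, and we exponentiate them as for Chiodo's formula [JPPZ].

The nodal terms give a sum over graphs of stable maps to $F$, with a fixed small insertion on each edge. The $\pi_*$-terms give any number of extra markings at each vertex, carrying a fixed small insertion.

Extra markings coming from $m\ge1$ carry a factor $\psi$, so they do not affect the other insertions. For $m=0$, the comparison of $\psi$-classes under forgetful maps changes every other insertion $a$ to $[e^{(\sum\ell(\nu)-\sigma_F^\sharp)/z}a]_+$. Together with the middle terms, the net effect at an original marking is $a\mapsto[G_F'a]_+$.

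**Step 3: stabilization.** Substitute Step 2 into Step 1, and group the graphs by their stabilization in $\overline M_{g,n}$.

The deleted genus-zero trees and the extra markings add up to a small insertion $\mathbf t(z)$. At each surviving vertex it occurs $m$ times with weight $1/m!$, for every $m\ge0$. The paths contracted to an edge add up to an edge tensor. The paths contracted to a leg add up to a linear operator on the insertion. None of these sums depends on the stable graph. They converge because only finitely many terms contribute to each order in $Q,\tau,\lambda^{-1}$.

Rescale the Novikov variables of $F$ by $e^{\sigma_F^\sharp}$. Solve $\sigma'=[M_F(\sigma')^{-1}\mathbf t]_+|_{z=0}$ by iteration, and set $\sigma_F=\sigma_F^\sharp+\sigma'$. Apply the ancestor–descendant relation at each vertex, treating $\mathbf t-\sigma'$ as an additional insertion. By the choice of $\sigma'$, this insertion becomes divisible by $z$.

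The result is a sum over stable graphs with

- a translate of $\bigoplus_F\Omega_F^{\sigma_F,c_F}$ at the vertices;
- a tensor $\varepsilon(z,z')$ on the edges;
- insertions $\mathcal L(a_i)$ on the legs, for a linear operator $\mathcal L$.

Let $\Phi$ be the restriction of $\mathcal L$ to insertions independent of $z$. At $Q=\tau=0$ we have $\Phi_F(0)=c_F(1+O(\lambda^{-1}))i_F^*$, so $\Phi$ is invertible. Every step respects the grading.

**Step 4: edges and translation.** The genus-zero graph sums detect their leg insertions. Indeed, if an insertion has lowest term $vz^k$, then the lowest term of the graph sum is $(-\psi)^k$ times a correlator of $v$ in a unital Frobenius algebra. This is nonzero for suitable other inputs once $n\ge k+3$. The same argument detects tensors in two variables on $\overline M_{0,n}\times\overline M_{0,n}$.

Restrict the graph sum to a genus-zero boundary divisor. By the self-intersection formula, we get two graph sums contracted with $\eta^{-1}+(z+z')\varepsilon$. By the gluing axiom for $W$, we get the same two sums contracted with $(\Phi(z)\otimes\Phi(z'))\eta_W^{-1}$. These tensors are therefore equal. So $\Phi$ is symplectic and $\varepsilon$ is the edge term of §2.1.

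It follows that $\Omega_W^\tau$ is a translate of the right side of (5), by some $T=vz^k+\cdots$ with $k\ge1$. Both theories have unit $1$. If $k=1$, the translation changes the unit to $1+v$, so $v=0$. If $k\ge2$, it changes $\Omega_{0,k+2}(a,1,\dots,1)$ by $\pm\eta(a,v)\kappa_{k-1}$, so again $v=0$ by the unit axiom. This proves (5).

**Step 5: legs.** The ancestor–descendant relation on $W$ and the detection principle give
$$\mathcal L(a)=\Phi\,[M_W^{-1}a]_+,$$
where $M_W^{-1}$ is expanded in $z^{-1}$ before truncating.

Fix an order in $Q,\tau,\lambda^{-1}$. Let $\Pi(z)=z^k\prod_c(1-z/c\lambda)^k$ with $k$ large. Here $c\lambda$ runs over the finitely many nonzero weights of $-\psi$ on fixed loci up to this order. Then $\Pi(-\psi)$ vanishes on the fixed loci defining $M_W$, so $[M_W^{-1}\Pi a]_+=\Pi\,M_W^{-1}a$.

The insertion $\Pi a$ also gives zero on a chain. On a genus-zero vertex contracted by stabilization, it gives zero for dimension reasons. So only legs lying directly on a surviving vertex contribute, and the truncations $[\ ]_+$ discard nothing. To the given order,
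$$\mathcal L(\Pi a)_F=\Pi\,M_F(\sigma_F)^{-1}G_F\,i_F^*a.$$
Dividing by $\Pi=z^k(1+O(\lambda^{-1}))$ proves (6). ∎

## 5. Proof of Theorem A

Let $W=\mathbb P(E\oplus\mathcal O)$, where $\mathcal O$ has equivariant Chern root $\delta_0=\lambda$. The fixed components are $Y$, with $\nu=h+\lambda$, and $X$, with $h=-\lambda$ and $\nu_i=\delta_i-\lambda$.

Write the Novikov monomials of $W$ as $y^{h\cdot\beta}Q^{\pi_*\beta}$, and put $y=q\lambda$. In this section a superscript $\circ$ denotes the value at $Q=\tau=0$, with $y$ retained.

Let $\mathbb K$ be the field of Puiseux series in $\lambda^{-1}$ over $\overline{\mathbb C(q)}$. It contains $\overline{\mathbb C(\lambda,y)}$. Since $\deg q=r>0$, homogeneity shows that $\Phi_F$ and $\sigma_F-\sigma_F^\sharp$ are defined over $\mathbb K[[Q,\tau]]$.

**Step 1: the data of the component $X$ are algebraic.** Genus-zero fibre class invariants are equivariant invariants of $\mathbb P^r$, as in [MP, §1.2]. So $M_W^\circ$ is $H^*(X)$-linear, and by [G1]
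$$M^\circ_W(h^k)=(h+zy\partial_y)^k\sum_{j\ge0}\frac{y^j}{\prod_{i=0}^r\prod_{m=1}^j(h+\delta_i+mz)},\qquad 0\le k\le r.$$

For each root $\xi$ of $\xi^r(\xi+\lambda)=y$, define $I^W_\xi=e^{\sigma_\xi^\circ/z}\Phi_\xi^\circ$ by the analogue of (2). It has $r+1$ variables with $x_0\cdots x_r=y$, and the critical point is $(\xi+\lambda,\xi,\dots,\xi)$ modulo $\delta_1,\dots,\delta_r$.

Let $\xi_0$ be the root $-\lambda+O(y)$. Eliminating $x_0$ and expanding $e^{x_0/z}$ gives
$$I^W_{\xi_0}(1)=y^{-\lambda/z}\sum_j\frac{y^j}{j!\,z^j}\prod_{i=1}^rG(\nu_i+jz).$$
Since $G(\nu-z)=\nu G(\nu)$, it follows that $I_{\xi_0}^W=y^{-\lambda/z}G_X\,i_X^*M_W^\circ$.

Put $N_W=(M_W^\circ)^{-1}M_W$. By (6), the equation
$$M_X(\sigma_\xi)\Phi_\xi=I_\xi^WN_W,\qquad\sigma_\xi=\sigma_\xi^\circ+s_\xi,\quad s_\xi^\circ=0,\tag{7}$$
is solved for $\xi=\xi_0$ by $\sigma_{\xi_0}=\sigma_X-\lambda\log y$ and $\Phi_{\xi_0}=\Phi_X$.

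Each $(Q,\tau)$-coefficient of $N_W$ is polynomial in $\lambda,y,z^{-1}$. To see this, take an ample class $\omega$ on $X$ and put $\partial_\omega Q^d=(\omega\cdot d)Q^d$. Then $N_W$ is determined recursively by
$$z\partial_{\tau^i}N_W=N_W(\phi_i*),\qquad z\partial_\omega N_W=N_W(\omega*)-\omega N_W.$$
The coefficients of the quantum product are polynomial in $\lambda,y$ by dimension, and at $Q=0$ the operator $\omega*$ is the nilpotent cup product. This gives the claim.

Now cancel $e^{\sigma_\xi^\circ/z}$ in (7). At order $n$ in $(Q,\tau)$, the equation expresses $z^{-1}s_\xi^{(n)}\Phi_\xi^\circ+\Phi^{(n)}_\xi$ through $N_W$ and lower orders. Since $\Phi_\xi^\circ(0)1$ is invertible, the residue applied to $1$ determines $s_\xi^{(n)}$. Then $\Phi_\xi^{(n)}$ is determined too.

The logarithms in $\sigma_\xi^\circ$ enter only through $e^{\sigma_\xi^\circ\cdot d}=\xi^{-c_1(E)\cdot d}$. Hence $s_{\xi_0}$ and $\Phi_{\xi_0}$ have coefficients in $\overline{\mathbb C(\lambda,y)}$.

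**Step 2: Galois conjugation.** The polynomial $\xi^r(\xi+\lambda)-y$ is irreducible over $\mathbb C(\lambda,y)$. Conjugating the solution for $\xi_0$ therefore solves (7) for every $\xi$. The sign of the square root in $\Phi_\xi^\circ$ is immaterial, since it cancels in the graph sum.

To first order in $\tau$ at $Q=0$, equation (7) reads
$$s_\xi\cup\Phi^\circ_\xi(0)1=\Phi^\circ_\xi(0)\tau.\tag{8}$$
So the $r+1$ classes $s_\xi$ can replace $\tau$ as formal coordinates.

At $Q=\tau=0$, the quantum ring is $H^*(X)[h]/(\prod_{i=0}^r(h+\delta_i)-y)$. It has one local factor for each $\xi$. Lift the idempotents to $\overline{\mathbb C(\lambda,y)}[[Q,\tau]]$ and apply Theorem 1.

By (5) and Theorem 1(b), the map $\Phi_{\xi_0}$ kills $\mathcal M_\xi$ for $\xi\ne\xi_0$. It also identifies the $\xi_0$-summand with $\Omega_X^{\sigma_{\xi_0},\Phi_{\xi_0}(0)1}$. By conjugation, the same statements hold for every root.

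The summands with $\xi\ne\xi_0$ make up the $Y$-summand of (5). So for these roots $\Phi_\xi=\Psi_\xi\Phi_Y$, where $\Psi=(\Psi_\xi)$ is symplectic, and
$$\Omega_Y^{\sigma_Y,u}=\Psi^*\bigoplus_{\xi\ne\xi_0}\Omega_X^{\sigma_\xi,\ \Psi_\xi(0)u}\tag{9}$$
for $u=\Phi_Y(0)1$. By (1), we may instead take $u=\lambda^{1/2}\Phi_Y^\circ(0)1$.

Put $N_Y=(M_Y(\sigma_Y)^\circ)^{-1}M_Y(\sigma_Y)$. It has the form $1+O(z^{-1})$, and $N_Y(1)=1+(\sigma_Y-\sigma_Y^\circ)/z+\cdots$. By (6), $N_Y\Phi_Y=\Phi_Y^\circ N_W$. So (7) becomes
$$M_X(\sigma_\xi)\Psi_\xi=e^{\sigma_\xi^\circ/z}\Psi_\xi^\circ N_Y.$$
Thus $\Psi$ and $\sigma_Y-\sigma_Y^\circ$ are obtained from the $s_\xi$ by the factorization (3), with initial data $(\sigma_\xi^\circ,\Psi_\xi^\circ)$.

**Step 3: the limit $\lambda\to\infty$ with $q$ and $s$ fixed.** The roots $\xi\ne\xi_0$ tend to the roots $\zeta$ of $\zeta^r=q$.

In $I_\xi^W$, substitute $x_0=\lambda e^{v/\sqrt\lambda}$. The phase becomes $\ell(\lambda)+v^2/2$, plus the phase of (2), plus $O(\lambda^{-1/2})$. The measure acquires a factor $\lambda^{-1/2}$. Therefore
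$$\sigma_\xi^\circ\to\sigma_\zeta^\circ\ \text{ modulo }H^0,\qquad \lambda^{1/2}\Phi_\xi^\circ(h^k)\to\Phi_\zeta^\circ(h^k)\quad(k<r).$$

Next,
$$\sigma_Y^\circ-\sigma_Y^\sharp\to0,\qquad\lambda^{1/2}\Phi_Y^\circ(h^k)\to h^k\quad(k<r).$$
At $q=0$, this is read off from (6) and $G(h+\lambda)$. Any term divisible by $q$ carries a negative power of $\lambda$, because these series have degrees $1$ and $k$, both less than $\deg q=r$.

All these maps are $H^*(X)$-linear, so $\Psi_\xi^\circ\to\Phi_\zeta^\circ$ and $u\to1$. The shift by $\sigma_Y^\sharp=\ell(\lambda)-h\log\lambda$ converts $y$ into $q$.

Each coefficient of the factorization and of (9) depends polynomially on finitely many of the initial data, on $\xi^{-1}$, on $\Psi^\circ(0)^{-1}$, and on the inverses of the units. We may therefore pass to the limit. This gives the stated formula and shows that $\Phi$ is symplectic. The analogue of (8) for (3) shows that $s\mapsto\tau$ is invertible. ∎

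## 6. Proof of Theorem B

**Theorem 4.** *Let $\mathbb C^*$ act on $W$. For a fixed component $F$, let $w_F$ be the sum of the weights of its normal bundle. Then*
$$\sum_Fw_F\,[\![F]\!]=0.$$

*Proof.* We may assume $W$ is connected. Take $u=1+\upsilon$, where $\upsilon=\sum\upsilon^i\phi_i$ is a formal even class. By (1) and (5),
$$\Omega_W^{\tau,u}=\Phi^*\bigoplus_F\Omega_F^{\sigma_F,u_F},\qquad u_F=\Phi_F(0)u.$$

Let $\kappa=\mathbb C(Q,\tau,\upsilon)$, and let $\omega$ be an ample class on $W$. Record orders of vanishing by the injective substitution $Q^\beta\mapsto t^{\omega\cdot\beta}Q^\beta$, $\tau\mapsto t\tau$, $\upsilon\mapsto t\upsilon$. Then $\Omega_W^{\tau,u}$ is defined over
$$\mathcal B=\kappa[\lambda][[t]][t^{-1}].$$
This is a regular, hence normal, domain. The leading $t$-coefficient of any unit of $\mathcal B$ is independent of $\lambda$. Put
$$K=\mathrm{Frac}\,\mathcal B\ \subset\ K'=\kappa((\lambda^{-1/2}))((t)).$$

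**Step 1: the summands of $W$ are the blocks of its fixed components.** Evaluation at $(\sigma_F,u_F)$, with $Q^d\mapsto e^{\sigma_F\cdot d}Q^{i_{F*}d}$, defines a homomorphism $\mathcal R_F\to K'$. I claim it is injective.

At $Q=0$, equation (6) gives
$$\sigma_F=i_F^*\tau+\sum\ell(\nu),\qquad u_F=e(\mathcal N_F)^{-1/2}\,i_F^*u.$$
The restriction $i_F^*$ is surjective after inverting $\lambda$. So the components of these two classes are independent affine coordinates in $(\tau,\upsilon)$.

Take a nonzero element $\sum f_dQ^d$ of $\mathcal R_F$. The part of its image of lowest Novikov degree is a finite sum $\sum f_d(\sigma_F,u_F)e^{\sigma_F\cdot d}Q^{i_{F*}d}$. Distinct $d$ give distinct linear forms on $H^{1,1}(F)$, and their exponentials are linearly independent over polynomials. This proves the claim.

Split $\Omega_W^{\tau,u}$ into local summands $\alpha$ over $\overline K$, and extend scalars to $\overline{K'}$. By the claim and Theorem 1(b), these summands correspond bijectively to the blocks of all the $F$, and are Givental equivalent to them. Write $F(\alpha)$ for the component to which $\alpha$ belongs.

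**Step 2: shift operators.** I use [I1, Theorem 3.14]; see also [I2, §2]. It provides operators $\mathbb S_\pm=S_\pm\circ e^{\mp z\partial_\lambda}$, with $S_\pm$ matrices over $\mathbb C[\lambda,z][[Q,\tau]]$, and classes $d_F^\pm\in H_2(W)$, such that
$$i_F^*M_W\,\mathbb S_\pm=Q^{d_F^\pm}\prod_\nu\frac{\prod_{c\le0}(\nu+cz)}{\prod_{c\le\mp w}(\nu+cz)}\;e^{\mp z\partial_\lambda}\,i_F^*M_W.$$
Since $G(\nu-z)=\nu G(\nu)$, the operator applied to $i_F^*M_W$ on the right is $Q^{d_F^\pm}G_F^{-1}e^{\mp z\partial_\lambda}G_F$. So (6) gives
$$\Phi_F\,\mathbb S_\pm=Q^{d_F^\pm}e^{\mp P_F}\,\Phi_F,\qquad P_F=M_F^{-1}\circ z\partial_\lambda\circ M_F=z\partial_\lambda+(\partial_\lambda\sigma_F)*.\tag{10}$$
The exponential converges $(z,Q,\tau)$-adically once the scalar $-\sum w\log(w\lambda)$ is split off from $P_F$.

At $z=0$, equation (10) identifies $\mathbb S_\pm$ with quantum multiplication by $Q^{d_F^\pm}\exp(\mp\partial_\lambda\sigma_F)$. Hence $\mathbb S_+|_{z=0}$ has a single eigenvalue $\gamma_\alpha\in\overline K$ on the summand $\alpha$. The eigenvalue of $\mathbb S_-|_{z=0}$ there is a Novikov monomial times $\gamma_\alpha^{-1}$. Thus both $\gamma_\alpha$ and $\gamma_\alpha^{-1}$ are integral over $\mathcal B$.

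At $t=0$ we have $\exp(-\partial_\lambda\sigma_F)=\prod\nu^w$. So, with $F=F(\alpha)$,
$$\gamma_\alpha=t^{\omega\cdot d_F^+}Q^{d_F^+}\prod_\nu(w\lambda)^w\cdot\big(1+\text{positive powers of }t\big).\tag{11}$$

**Step 3: Galois conjugate summands give blocks of the same type.** By Theorem 1(b), $\mathrm{Gal}(\overline K/K)$ permutes the submodules $\mathcal M_\alpha$, and it permutes the theories $\Omega_\alpha$ up to Givental equivalence. It remains to show that the operator induced by $D_F$ on $\mathcal M_\alpha[z^{-1}]$ is defined over $\overline K$ and is Galois equivariant, up to a scalar multiple of $z^{-1}$.

The equivariant operator $D_W=z\partial_z+\lambda\partial_\lambda+\mu_W-z^{-1}\mathcal E_W*$, written in the basis $\phi_i$, is defined over $K$. Conjugating it by $M_W$ and restricting to $F$ gives
$$z\partial_z+\lambda\partial_\lambda+\mu_F-\frac{c_1(F)}z-\sum_\nu\Big(\frac12+\frac\nu z\Big).$$
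We have $(z\partial_z+\nu\partial_\nu)\log G=-\frac12-\frac\nu z$, so conjugation by $G_F$ removes the last sum. By (6),
$$\Phi_FD_W=(D_F+\lambda z^{-1}P_F)\,\Phi_F.\tag{12}$$

By Lemma 2, $D_F$ and $P_F$ respect the summands. Transport them to $\mathcal M_\alpha$. There write $P_F=x+P_\alpha$, where the scalar $x$ is the eigenvalue of $(\partial_\lambda\sigma_F)*$. Then $P_\alpha$ is nilpotent modulo $z$, and $[P_\alpha,f]=z\partial_\lambda f$ for scalars $f$. So (10) becomes
$$\mathbb S_+=\gamma_\alpha\exp\Big(-\sum_{j\ge1}\frac{(-z)^j\,\partial_\lambda^jx}{(j+1)!}\Big)e^{-P_\alpha},\qquad\partial_\lambda x=-\frac{\partial_\lambda\gamma_\alpha}{\gamma_\alpha}.$$

This expresses $e^{-P_\alpha}$ in terms of $\mathbb S_+$, $\gamma_\alpha$ and $\partial_\lambda$. The $z$-adically convergent logarithm series then recovers $P_\alpha$. The derivation $\partial_\lambda$ extends uniquely to $\overline K$, so it commutes with the Galois action. Hence $P_\alpha$ is defined over $\overline K$ and is Galois equivariant.

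By (12), the same is true of $D_W-\lambda z^{-1}P_\alpha=D_F+\lambda x/z$, as required.

**Step 4: taking norms.** Let $O$ be a Galois orbit of summands. The product $\prod_{\alpha\in O}\gamma_\alpha$ lies in $K$. Both it and its inverse are integral over the normal ring $\mathcal B$, so it is a unit of $\mathcal B$. Its leading coefficient is therefore independent of $\lambda$. By (11),
$$\sum_{\alpha\in O}w_{F(\alpha)}=0.$$
By Step 3, all members of $O$ have the same type. Summing over the orbits proves the theorem. ∎

*Proof of Theorem B.* For $W=\mathbb P(E\oplus\mathcal O)$, the fixed components $\mathbb P(E)$ and $X$ have weight sums $1$ and $-r$. Theorem 4 gives
$$[\![\mathbb P(E)]\!]=r[\![X]\!].$$
For $W=\mathrm{Bl}_{Z\times0}(X\times\mathbb P^1)$, the fixed components are $\mathrm{Bl}_ZX$, $X$ and $Z$, with weight sums $1$, $-1$ and $1-r$. Theorem 4 gives part (2).

Bittner [B] proved that the group $K_0(\mathrm{Var})$ is generated by smooth projective varieties, subject to $[\emptyset]=0$ and
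$$[\mathrm{Bl}_ZX]-[\mathbb P(\mathcal N_{Z/X})]=[X]-[Z].$$
The two formulas just proved show that $[\![\cdot]\!]$ respects these relations. It also kills the classes $[X\times\mathbb P^1]-2[X]$, which span the ideal generated by $[\mathbb A^1]-1$.

For a Zariski locally trivial fibration, $[Y]=[X\times V]$. If $V$ is paved by affine spaces, then $[V]\equiv\chi(V)$ modulo that ideal. This proves part (1). ∎

## 7. Proof of Theorem C

Call a pair $(\Omega,D)$ *good* if every $l_m(D)$ preserves $\Omega$. This property is unchanged by field embeddings and, by (Q1), by Givental transformations. Replacing $D$ by $D+c/z$ changes the $l_m(D)$ by a unitriangular linear substitution. So goodness depends only on the type.

The potential of a direct sum is a product of potentials in separate variables. Hence a direct sum of pairs is good if and only if each summand is good.

By (Q2), the generic theory of $X$ is good if and only if $L_m\mathcal D_X=c_m\mathcal D_X$ for some scalars $c_m$. The relations $[L_m,L_n]=(m-n)L_{m+n}$ [Ge] force every $c_m$ to vanish. Therefore **$\mathrm{Vir}(X)$ holds if and only if every type occurring in $[\![X]\!]$ is good.**

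Parts (1) and (2) now follow from Theorem B, since all multiplicities there are positive.

For (3), weak factorization [AKMW] connects birational projective varieties by blow-ups and blow-downs with smooth centres, through projective varieties. In dimension at most $3$ the centres are points and curves. These satisfy the Virasoro conjecture, by the Witten–Kontsevich theorem and [OP]. Finally, $\mathrm{Vir}(\mathbb P^3)$ holds by [G2]. ∎
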